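\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}

\begin{document}

\begin{center}
{\bf\Large Almost sure exponential growth of energy\\[8pt]
for waves in media\\[8pt]
that are random in both space and time}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
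{\renewcommand{\thefootnote}{}
\footnotetext{MSC 2020 Subject Classifications. Primary: 35R60; Secondary: 35L05, 37H15, 60H25.}
\footnotetext{Keywords and phrases. Wave equation, time-varying random media, Lyapunov exponent, Fermi acceleration, time interfaces.}}

\begin{abstract}
We consider the wave equation on $\R^d$, $d\ge1$, with coefficients that are stationary random fields in space and are renewed independently at a sequence of random times. We show that the energy of every non-zero solution with compactly supported data grows exponentially, almost surely, and we give explicit lower bounds on the rate. This holds for smoothly modulated isotropic media in which the wave number of a ray is not conserved, and for abruptly switched media with random impedance. No weak disorder or high frequency limit is taken. Among isotropic media switched at Poisson times, the only exceptions are the time changes of the free wave equation.
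\end{abstract}

\section{Introduction}\label{sec1}

This paper shows that a medium which fluctuates randomly in space and in time amplifies every localized wave exponentially fast. The equation is
\begin{equation}\label{wave}
 \frac{\partial}{\partial t}\Big(\frac Zc\,\frac{\partial u}{\partial t}\Big)=\nabla\cdot(cZ\,\nabla u),
 \qquad t\ge0,\ x\in\R^d,
\end{equation}
where the wave speed $c(t,x)$ and the impedance $Z(t,x)$ are positive random fields. It describes sound and, for $d\le2$, polarized light. For two classes of media, in all dimensions and at any strength of the disorder, we prove that the energy
\[
 \cE(t)=\int_{\R^d}\Big(\frac Zc\,|\partial_tu|^2+cZ\,|\nabla u|^2\Big)\,dx
\]
satisfies $\liminf_{t\to\infty}t^{-1}\log\cE(t)\ge\lambda$ almost surely. The constant $\lambda>0$ is explicit, and it is the same for all non-zero compactly supported data. To our knowledge, almost sure results of this type were previously confined to cases that reduce to ordinary differential equations, chiefly coefficients that do not depend on $x$.

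It is helpful to look at that case first, informally. Suppose that $c$ and $Z$ are constant in space and jump at random times. For a standing wave $u=q(t)\cos(\xi\cdot x)$, set
\[
 z=(Z|\xi|)^{1/2}q+i\,(Z|\xi|)^{-1/2}\,\frac Zc\,\dot q .
\]
Between jumps, $z$ rotates with angular speed $c|\xi|$. When the impedance jumps from $Z$ to $Z'=e^{2r}Z$, the number $z$ is replaced by $z\cosh r+\bar z\sinh r$. If $|\xi|$ is large, then the phase of $z$ at the time of the jump is almost uniform, and the mean increase of $\log|z|^2$ is close to
\begin{equation}\label{phase}
 \frac1{2\pi}\int_0^{2\pi}\log|\cosh r+e^{i\theta}\sinh r|^2\,d\theta
 =\log\cosh^2r=\log\frac{(Z+Z')^2}{4ZZ'}\ge0 .
\end{equation}
When $c$ also depends on $x$, there is a second source of growth, which requires no jumps. The wave number of a narrow wave packet changes along its ray, its energy changes in proportion, and Liouville's theorem favors an increase. This is a form of Fermi acceleration.

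Both arguments concern high frequencies and bounded time intervals, and neither says much about a fixed solution. Such a solution starts with most of its energy at bounded frequencies. Once the coefficients depend on $x$, all frequencies are coupled, and it is not clear that the high frequencies will ever dominate, or that they will continue to do so. On $\R^d$, the bounded frequencies form an infinite-dimensional space, so they cannot be handled by compactness.

We get around this by following many solutions together. Take the translates of the initial data by the points of a fine lattice $\delta\Z^d$, and consider the volume of the parallelepiped that they span in phase space. There are $\delta^{-d}$ of these solutions per unit volume of $\R^d$, but only a bounded number of low frequency modes per unit volume. At every time, therefore, all but a fraction $O(\delta^d)$ of the directions in their span are of high frequency, and the volume grows at the high frequency rate. A volume is at most the product of the lengths of its sides, and by stationarity all the sides have the same law. This yields a bound for the one solution we started with. Two more ingredients are needed. Formula (\ref{phase}) only extends to subspaces on which the symplectic form vanishes, and we produce these by pairing opposite translations. To pass from expectations to almost sure statements, we use the submodularity of the logarithm of the volume.

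The paper is arranged as follows. Section \ref{sec2} describes the media and rewrites (\ref{wave}) as a first order equation. Section \ref{sec3} contains the volume argument, in the form of a general criterion (Theorem \ref{criterion}). We apply it to smoothly modulated media in Section \ref{sec4} (Theorem \ref{smooth}) and to abruptly switched media in Section \ref{sec5} (Theorem \ref{switch}). Together, these two theorems classify the isotropic media that are switched at Poisson times (Corollary \ref{dichotomy}).

We close this introduction with some remarks on earlier work. For coefficients that depend only on time, exponential growth was found by Sharabi, Lustig and Segev \cite{SLS}, analyzed by Carminati, Chen, Pierrat and Shapiro \cite{CCPS} and by Garnier \cite{Gar}, and observed for water waves in \cite{AWEF}. Each Fourier mode is then governed by a product of random $2\times2$ matrices, which is the setting of Furstenberg's theorem \cite{Fur}. The calculation (\ref{phase}) is the random phase approximation used in \cite{CCPS}. For disorder in both variables, the results we know of are perturbative or concern scaling limits: see Selvestrel, Rocha, Carminati and Pierrat \cite{SRCP} for the mean field, Borcea and S{\o}lna \cite{BS} for the front of a pulse, and \cite{AS,BGS} for kinetic equations. Growing solutions in particular time-periodic media were constructed by Colombini and Rauch \cite{CR}, and Davies and Hiltunen \cite{DH} study growth caused by attracting periodic rays in one dimension. For transport by random diffeomorphisms of a compact manifold, expansion of covectors is converted into estimates on Sobolev norms by Bedrossian, Flynn and Punshon-Smith \cite{BFP} and by DeWitt and Dolgopyat \cite{DD}. Our use of averaged symbols in Section \ref{sec4} is close to theirs, but they treat low frequencies by means of compactness or mixing. The subharmonicity argument of Section \ref{sec5} goes back to Herman \cite{Her}; see also Avila and Bochi \cite{AB} and, for volumes, Sadel \cite{Sad}. Lemma \ref{separation} is a quantitative form of a fact from prediction theory \cite{HL}. Lemma \ref{leader} combines Topkis's monotonicity of minimizers \cite{Top} with the perturbed leader method of online optimization \cite{KV,HK}.

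\section{Renewal media}\label{sec2}

A {\em block} is a random triple $(\tau,c,Z)$, where $\tau>0$ is a duration and $c,Z$ are smooth positive functions on $\R\times\R^d$. The following assumption is in force throughout the paper.

\medskip\noindent
{\bf Assumption A.} We have $\E[\tau^2]<\infty$. The functions $\log c$ and $\log Z$, and each of their partial derivatives, are bounded by deterministic constants. The law of the block is invariant under translations in $x$.
\medskip

We call the block {\em isotropic} if its law is also invariant under orthogonal transformations of $x$. No mixing or ergodicity in space is required.

Let $(\tau_n,c_n,Z_n)$, $n\ge1$, be independent copies of the block, and set $S_0=0$, $S_n=\tau_1+\cdots+\tau_n$. For $S_{n-1}\le t<S_n$, the coefficients in (\ref{wave}) are $c_n(t-S_{n-1},x)$ and $Z_n(t-S_{n-1},x)$. We interpret (\ref{wave}) as the system
\begin{equation}\label{system}
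 \partial_tu=\frac cZ\,v,\qquad \partial_tv=\nabla\cdot(cZ\,\nabla u),
\end{equation}
in which $\psi=(u,v)$ is continuous at the times $S_n$. We say that the medium {\em amplifies at rate $\lambda$} if, for every non-zero compactly supported $\psi(0)\in H^1\times L^2$,
\[
 \liminf_{t\to\infty}\frac1t\log\cE(t)\ge\lambda\qquad\mbox{almost surely.}
\]

\begin{example}\label{ex}
Let $V(x)=\sum_{j\in\Z^d}\epsilon_j\,\phi(Ox-j-y)$, where $\phi\in C_c^\infty(\R^d)$ is not zero, the $\epsilon_j$ are fair signs, $O$ is a uniform orthogonal matrix, $y$ is uniform in $[0,1]^d$, and all of these are independent. This field is stationary and isotropic, and it has a spectral density. In both examples below, we take $Z=1/c$. This corresponds to a non-magnetic material with permittivity $c^{-2}$.
\begin{itemize}
\item[(a)] {\em Smooth pulses.} Let $c(t,x)=\exp(\alpha\,g(t)V(x))$, where $g\in C_c^\infty(0,1)$ is not zero, $\alpha$ is uniform in $[-\alpha_0,\alpha_0]$ and independent of $V$, and $\tau\ge1$ is independent of $(\alpha,V)$. The coefficients of (\ref{wave}) are then smooth in $(t,x)$.
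\item[(b)] {\em Poisson switching.} Let $c(t,x)=\exp(\alpha_0V(x))$, and let $\tau$ be an independent exponential variable. The medium is redrawn at the times of a Poisson process.
\end{itemize}
We shall see that both media amplify at a positive rate, for every $\alpha_0>0$.
\end{example}

For a reason that will appear in Section \ref{sec3}, we let $u$ and $v$ take values in $\R^2$, so that (\ref{system}) consists of two uncoupled copies of the equation in the same medium. Let $\Lambda=(1-\Delta)^{1/2}$ and $\|f\|_{H^s}=\|\Lambda^sf\|_{L^2}$. We write $\|\cdot\|_s$ for the norm of the real Hilbert space
\[
 \cH_s=H^{s+1/2}\times H^{s-1/2}.
\]
Solutions of (\ref{system}) propagate with speed at most $\sup c$, and they preserve the symplectic form
$\omega(\psi,\psi')=\int(u\cdot v'-v\cdot u')\,dx$, which is defined on $\cH_0$. A subspace on which $\omega$ vanishes identically will be called {\em null}.

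We use the following standard facts \cite[Sections 18.1, 18.5 and 23.1]{Hor}. Let $S^m$ be the class of symbols with $|\partial_x^\alpha\partial_\xi^\beta p|\le C_{\alpha\beta}\langle\xi\rangle^{m-|\beta|}$ on $\R^{2d}$, where $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, and let $p^w$ be the Weyl quantization of $p$. If $p\in S^m$, then $p^w$ is bounded from $H^s$ to $H^{s-m}$ for all $s$. We say that any operator with this last property has {\em order $m$}. If also $q\in S^{m'}$, then $p^wq^w$ has symbol
\begin{equation}\label{product}
 pq+\frac1{2i}\{p,q\}\quad\mbox{modulo }S^{m+m'-2},
 \qquad\{p,q\}=\partial_\xi p\cdot\partial_xq-\partial_xp\cdot\partial_\xi q .
\end{equation}
Finally, if $p(t)$ is a smooth bounded family of real symbols in $S^1$, then $\partial_tz=-ip(t)^wz$ has a propagator that is unitary on $L^2$ and has norm at most $e^{C_s|t-t'|}$ on $H^s$. All these bounds depend on finitely many seminorms of the symbols. By Assumption A, the constants $C$, $C_T,\dots$ below are therefore deterministic.

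Fix one realization of $(c,Z)$. The analogue of the number $z$ of the introduction is
\begin{equation}\label{amplitude}
 z=\Phi_Z\psi=Z^{1/2}\Lambda^{1/2}u+i\,Z^{-1/2}\Lambda^{-1/2}v .
\end{equation}
The map $\Phi_Z$ is a real-linear isomorphism from $\cH_s$ onto the complex space $H^s$, with deterministic bounds, and it is an isometry when $Z=1$. It turns $\omega$ into the imaginary part of the $L^2$ inner product. Define
\[
 P=Z^{1/2}\Lambda^{1/2}\,\frac cZ\,\Lambda^{1/2}Z^{1/2}.
\]
This operator commutes with complex conjugation. Inverting it factor by factor, we see that $P^{-1}$ is symmetric, positive and of order $-1$. In particular, $P$ is positive and self-adjoint with domain $H^1$. Let $W(t)$ be the propagator of $\partial_tz=-iP(t)z$ from time $0$ to time $t$.

\begin{prop}\label{reduction}
Let $s\in\R$, let $\psi(t)\in\cH_s$, $t\in\R$, solve (\ref{system}) with the coefficients of a single block, and set $z(t)=\Phi_{Z(t)}\psi(t)$. Then
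\begin{align}
 \|\psi(t)\|_s^2&\le e^{C(1+|t-t'|)}\|\psi(t')\|_s^2, && t,t'\in\R,\label{apriori}\\
 \|z(t)-W(t)z(0)\|_{H^s}&\le C_T\|z(0)\|_{H^{s-1}}, && |t|\le T.\label{approx}
\end{align}
\end{prop}

\begin{proof}
Set $\beta=\frac12\partial_t\log Z$ and $Q=-Z^{-1/2}\Lambda^{-1/2}\nabla\cdot cZ\,\nabla\Lambda^{-1/2}Z^{-1/2}$. In terms of $z=f+ig$, the system (\ref{system}) reads $\partial_tf=\beta f+Pg$, $\partial_tg=-\beta g-Qf$. That is,
\begin{equation}\label{zeq}
 \partial_tz=-iPz+\beta\bar z+i(P-Q)\,\mathrm{Re}\,z .
\end{equation}
In a product of the form $p^wq^wp^w$, the Poisson brackets in (\ref{product}) cancel. It follows that $P$ and $Q$ both have symbol $c\langle\xi\rangle$ modulo $S^{-1}$, so $P-Q$ has order $-1$. The last two terms of (\ref{zeq}) are thus bounded on $H^s$, and (\ref{apriori}) follows from Gronwall's lemma.

Let $\cK=\frac{i\beta}{2c}\Lambda^{-1}$. Then $i(\cK P+P\cK)+\beta$ has order $-1$. By (\ref{zeq}) and its complex conjugate,
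\[
 (\partial_t+iP)(z+\cK\bar z)=R(t)z,
\]
where $R(t)$ is real-linear and of order $-1$. Since $\cK$ also has order $-1$, we obtain (\ref{approx}) from Duhamel's formula and (\ref{apriori}) with $s-1$ in place of $s$.
\end{proof}

We write $U_n$ for the map $\psi(S_{n-1})\mapsto\psi(S_n)$. These operators are i.i.d. By (\ref{apriori}) and the law of large numbers, the energy cannot grow faster than exponentially.

\section{From volumes to individual solutions}\label{sec3}

Let $M$ be an injective linear map between real Hilbert spaces, and let $L$ be a finite-dimensional subspace with orthonormal basis $e_1,\dots,e_k$. Set
\[
 \cJ(M,L)=\log\det\big(\langle Me_i,Me_j\rangle\big)_{1\le i,j\le k},
\]
with $\cJ(M,\{0\})=0$. Then $\cJ(M'M,L)=\cJ(M',ML)+\cJ(M,L)$. A Gram determinant is the product of the squared distances from each vector to the span of the preceding ones. Hence, if $e^{-K}\|\psi\|^2\le\|M\psi\|^2\le e^K\|\psi\|^2$ for all $\psi$, then
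\begin{equation}\label{codim}
 |\cJ(M,L)-\cJ(M,L')|\le K(\dim L-\dim L')\qquad\mbox{for }L'\subset L.
\end{equation}
We call a finite-dimensional subspace $L$ of $\cH_s$ {\em $\eta$-high} if $\|\psi\|_{s-1}\le\eta\|\psi\|_s$ for all $\psi\in L$. The following criterion is the main result of this section.

\begin{thm}\label{criterion}
Let $s\in\{0,\frac12\}$ and $\gamma\in\R$. Suppose that there are $m\ge1$ and $\eta>0$ such that
\begin{equation}\label{hyp}
 \E\big[\cJ(U_m\cdots U_1,L)\big]\ge m\gamma\dim L
\end{equation}
for every null $\eta$-high subspace $L$ of $\cH_s$. Then the medium amplifies at rate $\gamma/\E[\tau]$.
\end{thm}

The proof rests on three lemmas. The first one counts the low frequency directions.

\begin{lem}\label{count}
Let $s\in\{0,\frac12\}$ and $\ell\ge1$. Let $L\subset\cH_s$ be a finite-dimensional space of functions supported in $[-\ell,\ell]^d$. Then $L$ has an $\eta$-high subspace $L'$ of codimension at most $C_\eta\ell^d$, which depends measurably on $L$.
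\end{lem}

\begin{proof}
Let $R=2/\eta$ and let $\Pi$ be the Fourier projection onto $\{|\xi|\le R\}$. Then
\[
 \|\psi\|_{s-1}^2\le\|\Pi\psi\|_s^2+R^{-2}\|\psi\|_s^2 .
\]
Let $L'$ be spanned by the eigenvectors of the quadratic form $\|\Pi\psi\|_s^2$ on $L$ whose eigenvalues are at most $R^{-2}$. Then $L'$ is $\eta$-high, and its codimension is at most $R^2$ times the trace of the form.

To bound the trace, choose $\chi$ equal to $1$ near the cube, with $\|\chi\|_{H^1}^2\le C\ell^d$. For $\psi\in L$, each component of $\hat\psi(\xi)$ is the pairing of a component of $\psi$ with $\chi(x)e^{-ix\cdot\xi}$. For an orthonormal basis $(e_j)$ of $L$ and $|\xi|\le R$, Bessel's inequality therefore gives $\sum_j|\hat e_j(\xi)|^2\le C_R\ell^d$. It remains to integrate over $|\xi|\le R$.
\end{proof}

The second lemma shows that the translates $\psi^x=\psi(\cdot-x)$ do not start out too close to being linearly dependent.

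\begin{lem}\label{separation}
Let $\psi\in\cH_{1/2}$ be non-zero and compactly supported, and let $s\in\{0,\frac12\}$. There is $C_0<\infty$ with the following property. Let $0<\delta\le1$, let $X\subset\delta\Z^d$ be finite, and let $(a_x)_{x\in X}$ be real numbers with $a_x=1$ at the lexicographically largest point of $X$. Then
\[
 \log\Big\|\sum_{x\in X}a_x\psi^x\Big\|_s^2\ge-C_0\delta^{-d}.
\]
\end{lem}

\begin{proof}
Let $\phi$ be a non-zero scalar component of $\psi$, and set $a(\xi)=\sum a_xe^{-ix\cdot\xi}$. Write $\mathrm{Av}$ for the average over the cube $[-\pi/\delta,\pi/\delta]^d$. On this cube, $\langle\xi\rangle^{-1}\ge\delta/C$. By Plancherel's theorem and Jensen's inequality,
\[
 \log\Big\|\sum a_x\psi^x\Big\|_s^2\ge-C+\log\mathrm{Av}\,|a\hat\phi|^2
 \ge-C+2\,\mathrm{Av}\log|a|+2\,\mathrm{Av}\log|\hat\phi| .
\]
The mean of the logarithm of the modulus of a polynomial over the unit circle is at least the logarithm of the modulus of its leading coefficient. Applying this to the variables $e^{-i\delta\xi_1},\dots,e^{-i\delta\xi_d}$ in turn, we get $\mathrm{Av}\log|a|\ge0$.

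Since $\phi$ has compact support, there are $A,\rho>0$ such that the entire function $f(\zeta)=A^{-1}e^{i\rho(\zeta_1+\cdots+\zeta_d)}\hat\phi(\zeta)$ satisfies $|f|\le1$ when all $\mathrm{Im}\,\zeta_j\ge0$. Choose a point of the open product of half-planes at which $f\ne0$. The Poisson inequality for the subharmonic function $\log|f|$, applied in each variable, gives
\[
 \int_{\R^d}\log|f(\xi)|\prod_{j=1}^d\frac1{1+\xi_j^2}\,d\xi>-\infty .
\]
The integrand is non-positive, and the weight is at least $\delta^{2d}/C$ on the cube. Hence $\mathrm{Av}\log|f|\ge-C\delta^{-d}$, and the lemma follows.
\end{proof}

A function $G$ on the subsets of a finite set $I$ is {\em submodular} if
\[
 G(X\cup Y)+G(X\cap Y)\le G(X)+G(Y).
\]
Equivalently, $G(X\cup\{x\})-G(X)$ is non-increasing in $X\not\ni x$. The third lemma says that if submodular functions do not decrease much on sets chosen in advance, then they do not decrease much on sets chosen with hindsight.

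\begin{lem}\label{leader}
Let $|I|\le N$. Let $G_0,\dots,G_n$ be random submodular functions on the subsets of $I$, adapted to a filtration $(\cF_j)$, with $G_j(\emptyset)=0$ and with $G_0\ge0$ deterministic. Set $\Delta_j=G_{j+1}-G_j$. Suppose that for $0\le j<n$:
\begin{itemize}
\item[(a)] $|\Delta_j(X)-\Delta_j(Y)|\le K_j|X\triangle Y|$ for all $X,Y$, where $K_j>0$ and $\E[K_j^2]\le K^2$;
\item[(b)] $\E[\Delta_j(X)]\ge-bN$ for every $\cF_j$-measurable random set $X$.
\end{itemize}
Then $\E[\min_XG_n(X)]\ge-N(bn+4K\sqrt n)$.
\end{lem}

\begin{proof}
We first make an observation. Suppose that $G$ is submodular, $H$ is strictly increasing with respect to inclusion, $X$ minimizes $G$, and $Y$ minimizes $G+H$. Then $Y\subset X$. Indeed, $G(Y)-G(X\cap Y)\ge G(X\cup Y)-G(X)\ge0$, so otherwise $G+H$ would be strictly smaller at $X\cap Y$ than at $Y$.

For $\theta\in\R$, let $g_j(\theta)=\min_X(G_j(X)+\theta|X|)$, and let $X_j(\theta)$ be the first minimizer in some fixed list of the subsets of $I$. By the observation, $X_j(\theta)$ is non-increasing in $\theta$. By (a), the two functions $2K_j|X|\pm\Delta_j(X)$ are strictly increasing, so the observation also gives
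\[
 X_j(\theta+2K_j)\subset X_{j+1}(\theta)\subset X_j(\theta-2K_j).
\]
The set $X_j(\theta)$ lies between the same two sets. Therefore
\begin{equation}\label{stable}
 \int_\R|X_{j+1}(\theta)\triangle X_j(\theta)|\,d\theta
 \le\int_\R\big(|X_j(\theta-2K_j)|-|X_j(\theta+2K_j)|\big)\,d\theta\le4K_jN .
\end{equation}
Next,
\[
 g_{j+1}(\theta)\ge g_j(\theta)+\Delta_j(X_{j+1}(\theta))
 \ge g_j(\theta)+\Delta_j(X_j(\theta))-K_j|X_{j+1}(\theta)\triangle X_j(\theta)| .
\]
Let $\bar g_j$ be the average of $g_j$ over $[0,\Theta]$. By (b) and (\ref{stable}),
\[
 \E[\bar g_{j+1}]\ge\E[\bar g_j]-bN-4K^2N/\Theta .
\]
We have $\bar g_0=0$ and $\min_XG_n(X)\ge\bar g_n-\Theta N$. Summing over $j$ and taking $\Theta=2K\sqrt n$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Let $\psi$ be the scalar initial data. Set $M_j=U_{mj}\cdots U_{m(j-1)+1}$ and $M^{(j)}=M_j\cdots M_1$, and let $\cF_j$ be generated by the first $mj$ blocks. Fix $\varepsilon>0$. The main step is to show that
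\begin{equation}\label{tail}
 p_n:=\Prob\big\{\log\|M^{(n)}\psi\|_s^2\le n(m\gamma-\varepsilon)\big\}\le Cn^{-1/4},
\end{equation}
where, here and below, $C$ does not depend on $n$. Let
\[
 \delta=n^{-1/(2d)},\qquad\Gamma=\delta\Z^d\cap[0,n]^d,\qquad N=|\Gamma|\ge n^{d+1/2}.
\]

Fix $y\in\Gamma+\Gamma$ and let $I=\Gamma\cap(y-\Gamma)$. For $x\in I$, let $\Psi_x$ be the $\R^2$-valued data whose two components are $\psi^x$ and $\psi^{y-x}$. The function $h(x)=\omega(\psi^x,\psi)$ is odd, since $\omega$ is antisymmetric and translation invariant. Hence
\[
 \omega(\Psi_x,\Psi_{x'})=h(x-x')+h(x'-x)=0 .
\]
For $X\subset I$, the space $L_j(X)$ spanned by $M^{(j)}\Psi_x$, $x\in X$, is therefore null.

Let $F_j(X)$ be the logarithm of the Gram determinant of these vectors in $\cH_s$. By Lemma \ref{separation}, applied to the first components, $F_0(X)\ge-C_0\sqrt n\,|X|$. In particular, $\dim L_j(X)=|X|$. The function $F_j$ is submodular, because $F_j(X\cup\{x\})-F_j(X)$ is the logarithm of the squared distance from $M^{(j)}\Psi_x$ to $L_j(X)$. We apply Lemma \ref{leader} to
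\[
 G_j(X)=F_j(X)+(C_0\sqrt n-jm\gamma)|X|,
\]
whose increments are $\Delta_j(X)=\cJ(M_{j+1},L_j(X))-m\gamma|X|$.

By (\ref{apriori}) and (\ref{codim}), condition (a) holds with $K_j=C(1+S_{m(j+1)}-S_{mj})$. To check (b), let $X$ be $\cF_j$-measurable. By finite speed of propagation, the elements of $L_j(X)$ are supported in $[-\ell,\ell]^d$, where $\ell=C(n+S_{mj})$. Lemma \ref{count} provides an $\cF_j$-measurable, null, $\eta$-high subspace of $L_j(X)$, with codimension
\[
 \nu\le\min\big(N,\,C(n+S_{mn})^d\big).
\]
Since $M_{j+1}$ and $K_j$ are independent of $\cF_j$, (\ref{hyp}) and (\ref{codim}) give $\E[\Delta_j(X)\mid\cF_j]\ge-C\nu$. By Chebyshev's inequality,
\[
 \E[\nu]\le Cn^d+N\,\Prob\{S_{mn}>2mn\E[\tau]\}\le Cn^d+CN/n\le CNn^{-1/2}.
\]
So (b) holds with $b=Cn^{-1/2}$, and we conclude that
\begin{equation}\label{minG}
 \E\big[\min_XG_n(X)\big]\ge-CN\sqrt n .
\end{equation}

Now let $\Sigma$ be the random set of $x\in\Gamma$ such that $\log\|M^{(n)}\psi^x\|_s^2\le n(m\gamma-\varepsilon)$, and take $X=\Sigma\cap(y-\Sigma)$. By Hadamard's inequality, for large $n$,
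\[
 G_n(X)\le(\log2+C_0\sqrt n-\varepsilon n)|X|\le-\tfrac12\varepsilon n|X| .
\]
With (\ref{minG}), this gives $\E|\Sigma\cap(y-\Sigma)|\le CNn^{-1/2}$, uniformly in $y$. There are at most $2^dN$ values of $y$, and $\E|\Sigma|=Np_n$ by stationarity. Therefore
\[
 (Np_n)^2\le\E\big[|\Sigma|^2\big]=\sum_y\E|\Sigma\cap(y-\Sigma)|\le CN^2n^{-1/2},
\]
which proves (\ref{tail}).

By the Borel--Cantelli lemma, almost surely, the event in (\ref{tail}) occurs for only finitely many of the integers $n_i=i^5$. Let $S_{mn_i}\le t\le S_{mn_{i+1}}$. For large $i$, (\ref{apriori}) gives
\[
 \log\|\psi(t)\|_s^2\ge n_i(m\gamma-\varepsilon)-C\sum_{mn_i<j\le mn_{i+1}}(1+\tau_j).
\]
Since $n_{i+1}/n_i\to1$, the strong law of large numbers shows that the sum is $o(n_i)$ and that $t/n_i\to m\E[\tau]$. Letting $\varepsilon\downarrow0$, we obtain $\liminf t^{-1}\log\|\psi(t)\|_s^2\ge\gamma/\E[\tau]$. Finally, $u(t)$ is supported in a ball of radius $C(1+t)$, so Poincar\'e's inequality gives
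\[
 \|\psi(t)\|_s^2\le\|\psi(t)\|_{1/2}^2\le C(1+t)^2\cE(t).
\]
The theorem follows.
\end{proof}

\section{Growth in smoothly modulated media}\label{sec4}

In this section, the impedance does not jump at the renewal times.

\medskip\noindent
{\bf Assumption B.} Almost surely, $Z(0,\cdot)=Z(\tau,\cdot)=1$.
\medskip

Any other deterministic constant would do, since multiplying $Z$ by a constant does not change (\ref{wave}). The rays of a block are the solutions of
\begin{equation}\label{rays}
 \dot x=c(t,x)\,\frac\xi{|\xi|},\qquad\dot\xi=-|\xi|\,\nabla c(t,x).
\end{equation}
Let $\Xi(x,\xi)$ be the wave vector at time $\tau$ of the ray that starts from $(x,\xi)$ at time $0$. It is positively homogeneous of degree one in $\xi$. Set $\mu(x,\xi)=|\Xi(x,\xi)|/|\xi|$, so that $|\log\mu|\le C\tau$, and define
\[
 \gamma_1=\inf_{|e|=1}\E[\log\mu(0,e)].
\]

\begin{thm}\label{smooth}
Suppose that Assumptions A and B hold.
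\begin{itemize}
\item[(a)] The medium amplifies at rate $\gamma_1/\E[\tau]$.
\item[(b)] If the block is isotropic, then $\gamma_1>0$ unless $\mu(0,e)=1$ almost surely.
\end{itemize}
\end{thm}

\begin{proof}
(a) We check (\ref{hyp}) with $s=\frac12$, $m=1$ and any $\gamma<\gamma_1$. Fix $\varepsilon>0$, and let $L$ be an $\eta$-high subspace of dimension $k$. By (\ref{apriori}), $|\cJ(U_1,L)|\le Ck(1+\tau)$. Choose $T$ so large that the event $\{\tau>T\}$ contributes at most $\varepsilon k$ to $\E|\cJ(U_1,L)|$ and at most $\varepsilon$ to $\E|\log\mu(0,e)|$, for all $L$ and $e$. We now work on $\{\tau\le T\}$.

Identify $\psi\in\cH_{1/2}$ with $f=\Lambda u+iv\in L^2$. This is an isometry, and $\|f\|_{H^{-1}}\le\eta\|f\|_{L^2}$ on $L$. Let
\[
 A=\Lambda^{-1/2}W(\tau)^*\Lambda W(\tau)\Lambda^{-1/2}.
\]
Then $C_T^{-1}\le A\le C_T$. By (\ref{approx}) and Assumption B, $\|U_1\psi\|_{1/2}^2\ge(1-C_T\eta)\langle f,Af\rangle$ on $L$. Let $f_1,\dots,f_k$ be a real-orthonormal basis of $L$ that diagonalizes the quadratic form $\langle f,Af\rangle$. For small $\eta$, Jensen's inequality for the spectral measures of $A$ gives
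\begin{equation}\label{trace}
 \cJ(U_1,L)\ge\sum_{j=1}^k\log\langle f_j,Af_j\rangle-C_T\eta k
 \ge\sum_{j=1}^k\langle f_j,(\log A)f_j\rangle-C_T\eta k .
\end{equation}
The last sum is the trace of a quadratic form on $L$, so in it we may replace $(f_j)$ by a deterministic orthonormal basis.

We compute $A$ by Egorov's argument. Let $\chi(\xi)$ be smooth, with $0\le\chi\le1$, equal to $0$ near the origin and to $1$ for $|\xi|\ge1$. Let $q(t,x,\xi)$ be $\chi(\xi)$ times the length of the wave vector at time $\tau$ of the ray that passes through $(x,\xi)$ at time $t$. These symbols are bounded in $S^1$, uniformly for $0\le t\le\tau\le T$. For $|\xi|>1$, we have $\partial_tq+\{c|\xi|,q\}=0$. By (\ref{product}), the operator
\[
 \frac d{dt}\big(W^*q^wW\big)=W^*\big(\partial_tq^w+i[P,q^w]\big)W
\]
therefore has order $0$. Since $q(\tau)=\chi|\xi|$ and $q(0)=\chi|\xi|\mu$, integration over $[0,\tau]$ shows that $A-(\chi\mu)^w$ has order $-1$.

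Choose a real polynomial $p$ with $|p-\log|\le\varepsilon$ on a deterministic compact subinterval of $(0,\infty)$ that contains the spectrum of $A$ and the range of $\mu$. Then $\log A\ge p(A)-\varepsilon$. By (\ref{product}), $p(A)-(\chi\,p(\mu))^w$ has order $-1$, with bounds that depend only on $T$ and $p$. By stationarity, the averaged symbol
\[
 \E\big[1_{\{\tau\le T\}}\,\chi(\xi)\,p(\mu(x,\xi))\big]
\]
does not depend on $x$, so its quantization is a Fourier multiplier. This multiplier is bounded, and it is at least $\gamma_1-2\varepsilon$ for $|\xi|\ge1$. For a deterministic unit vector $f\in L$, it follows that
\[
 \E\big[1_{\{\tau\le T\}}\langle f,(\log A)f\rangle\big]\ge\gamma_1-3\varepsilon-C_{T,p}\,\eta .
\]
By (\ref{trace}), $\E[\cJ(U_1,L)]\ge(\gamma_1-5\varepsilon)k$ when $\eta$ is small enough. Theorem \ref{criterion} now gives (a).

(b) The flow (\ref{rays}) is Hamiltonian, so it preserves Lebesgue measure. On $\{\tau\le T\}$, it maps the set $\{|x|\le R,\ |\Xi(x,\xi)|\le1\}$ into $\{|x|\le R+CT,\ |\xi|\le1\}$. For each $x$, the volume of $\{\xi:|\Xi(x,\xi)|\le1\}$ is the volume of the unit ball times the average of $\mu(x,e)^{-d}$ over $|e|=1$. By stationarity and isotropy,
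\[
 R^d\,\E\big[1_{\{\tau\le T\}}\,\mu(0,e)^{-d}\big]\le(R+CT)^d .
\]
Let $R\to\infty$ and then $T\to\infty$. With $Y=\log\mu(0,e)$, we get $\E[e^{-dY}]\le1$. Hence
\[
 d\,\gamma_1=d\,\E[Y]\ge\E\big[e^{-dY}-1+dY\big],
\]
and the right-hand side is positive unless $Y=0$ almost surely.
\end{proof}

\begin{rem}
We have $\gamma_1>0$ in Example \ref{ex}(a). Indeed, $\frac d{dt}\log|\xi|=-\nabla c\cdot\xi/|\xi|$ along a ray. If $e_1$ is the first coordinate vector, then
\[
 \frac\partial{\partial\alpha}\log\mu(0,e_1)\Big|_{\alpha=0}=-\int g(t)\,\partial_1V(te_1)\,dt .
\]
The second moment of the right-hand side is the integral of $\xi_1^2|\hat g(\xi_1)|^2$ against the spectral density of $V$. It is positive, because $\hat g$ has isolated zeros. So, with positive probability, the smooth function $\alpha\mapsto\mu(0,e_1)$ is not identically $1$ on $[-\alpha_0,\alpha_0]$.
\end{rem}

\section{Growth in abruptly switched media}\label{sec5}

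We now replace Assumption B by the following one, which holds in Example \ref{ex}(b).

\medskip\noindent
{\bf Assumption C.} The functions $c$ and $Z$ of a block depend only on $x$. The duration $\tau$ is independent of $(c,Z)$ and has a density.
\medskip

For $a>0$, let
\[
 \varphi(a)=\E\Big[\log\frac{(a+Z(0))^2}{4aZ(0)}\Big],
 \qquad\mbox{and set}\qquad
 \gamma_2=\E\Big[\inf_{x\in\R^d}\varphi(Z(x))\Big].
\]
If $Z$ is constant in space, then $\gamma_2$ is the mean of the random phase value (\ref{phase}).

\begin{thm}\label{switch}
Under Assumptions A and C, the medium amplifies at rate $\gamma_2/\E[\tau]$. Moreover, $\gamma_2>0$ unless $Z$ is a deterministic constant.
\end{thm}

We first treat a single switch. Fix a realization of $(c,Z)$, so that $P$ does not depend on time and $W(t)=e^{-itP}$. Let $V(t)$, $t\in\R$, now denote the real-linear map $z(0)\mapsto z(t)$ of Proposition \ref{reduction}. If the next impedance is $Z'=e^{2r}Z$, then
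\[
 Bz:=\Phi_{Z'}\Phi_Z^{-1}z=(\cosh r)\,z+(\sinh r)\,\bar z .
\]
In the definition of $\cJ$, we regard the complex space $L^2$ as a real Hilbert space. A real subspace of $L^2$ is null if the complex inner product is real on it, and it is $\eta$-high if $\|z\|_{H^{-1}}\le\eta\|z\|_{L^2}$ on it. Both $B$ and $V(t)$ map null subspaces to null subspaces.

\begin{lem}\label{onestep}
For every $\varepsilon>0$, there is $\eta>0$, not depending on the realization $(c,Z)$, such that for every null $\eta$-high subspace $L\subset L^2$,
\[
 \E\big[\cJ(BV(\tau),L)\big]\ge\Big(\inf_x\varphi(Z(x))-\varepsilon\Big)\dim L .
\]
Here the expectation is over $\tau$ and an independent copy $Z'$ of the impedance.
\end{lem}

\begin{proof}
Let $k=\dim L$. We hold $Z'$ fixed until the last step, and set $h(t)=\cJ(BV(t),L)$. By (\ref{apriori}), $|h(t)|\le Ck(1+|t|)$.

For an injective complex-linear map $F:\C^k\to L^2$, let $D(F)=\log\det(F^*F)$. Each singular value is a $1$-Lipschitz function of $F$. Consequently, if the singular values of $F$ are at least $1/C$ and $\|F-F'\|\le1/(2C)$, then
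\begin{equation}\label{lip}
 |D(F)-D(F')|\le4Ck\,\|F-F'\| .
\end{equation}
Let $e_1,\dots,e_k$ be a real-orthonormal basis of $L$. Since $L$ is null, it is also complex-orthonormal. Let $Y_t$, $\bar Y_t$ and $H_t$ be the complex-linear maps from $\C^k$ to $L^2$ whose $j$-th columns are $e^{-itP}e_j$, its complex conjugate, and $BV(t)e_j$, respectively. Then $Y_t$ and $\bar Y_t$ are isometries. The matrix $H_t^*H_t$ is real because $BV(t)L$ is null, so $h(t)=D(H_t)$.

For $\mathrm{Im}\,\zeta\ge0$, define
\[
 F_t(\zeta)=(\cosh r)\,Y_t+(\sinh r)\,e^{2i\zeta P}\,\bar Y_t .
\]
Since $P\ge0$, the operator $e^{2i\zeta P}$ is a contraction. The singular values of $F_t(\zeta)$ thus lie between $1-\sup|\tanh r|\ge1/C$ and $C$. The map $\zeta\mapsto F_t(\zeta)$ is holomorphic in the upper half-plane and continuous up to the boundary. As $D(F)$ is the logarithm of the squared norm of the exterior product of the columns of $F$, the function $D(F_t(\zeta))$ is subharmonic. It is also continuous on the closed half-plane and bounded by $Ck$. If $\sigma$ is a Cauchy variable of scale $\kappa<1$, independent of everything else, the Poisson inequality gives
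\[
 \E[D(F_t(\sigma))]\ge D(F_t(i\kappa)).
\]
Because $P^{-1}$ has order $-1$,
\[
 \|e^{-2\kappa P}\bar Y_t\|=\|e^{-2\kappa P}Y_0\|\le\kappa^{-1}\|P^{-1}Y_0\|\le C\eta/\kappa .
\]
For small $\eta/\kappa$, we may therefore compare $F_t(i\kappa)$ with $(\cosh r)Y_t$ by means of (\ref{lip}). Applying Jensen's inequality in an eigenbasis of $Y_t^*(\cosh^2r)Y_t$, we arrive at
\begin{equation}\label{herman}
 \E[D(F_t(\sigma))]\ge\sum_{j=1}^k\int\log\cosh^2r(x)\;|e^{-itP}e_j(x)|^2\,dx-Ck\eta/\kappa .
\end{equation}

Next, we compare $F_t(\sigma)$ with $H_{t+\sigma}$. Let $|t+\sigma|\le T$. By (\ref{approx}), applied to the real and imaginary parts of a vector in $\C^k$,
\[
 \big\|H_{t+\sigma}-(\cosh r)\,e^{-i\sigma P}Y_t-(\sinh r)\,e^{i\sigma P}\bar Y_t\big\|\le C_T\eta .
\]
The commutators of $P$ with $\cosh r$ and $\sinh r$ have order $0$, so the commutators of $e^{i\sigma P}$ with these functions have norm at most $C|\sigma|$. Hence $\|e^{i\sigma P}H_{t+\sigma}-F_t(\sigma)\|\le C_T\eta+C|\sigma|$. Multiplication on the left by a unitary operator does not change $D$. By (\ref{lip}), when $\eta$ and $|\sigma|$ are small,
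\begin{equation}\label{shift}
 |h(t+\sigma)-D(F_t(\sigma))|\le k\,(C_T\eta+C|\sigma|).
\end{equation}

Let $h_T=h\,1_{[-T,T]}$, where $T>1$, and let $d(\kappa)$ be the total variation distance between the laws of $\tau$ and $\tau+\sigma$. Since $\tau$ has a density, $d(\kappa)\to0$ as $\kappa\to0$. We replace $h(\tau)$ by $h_T(\tau)$, then by $h_T(\tau+\sigma)$, and then by $D(F_\tau(\sigma))$. For the last replacement, we use (\ref{shift}) on the event $\{\tau\le T-1,\ |\sigma|\le\sqrt\kappa\}$. Off this event, both quantities are bounded by $CkT$, and $\Prob\{|\sigma|>\sqrt\kappa\}\le\sqrt\kappa$. We obtain
\[
 \frac1k\,\big|\E[h(\tau)]-\E[D(F_\tau(\sigma))]\big|
 \le C\,\E\big[(1+\tau)1_{\{\tau>T-1\}}\big]+CT\big(d(\kappa)+\sqrt\kappa\big)+C_T\eta .
\]
Choose $T$ large, then $\kappa$ small, and then $\eta$ small. Together with (\ref{herman}), this gives
\[
 \E[h(\tau)]\ge\E\Big[\sum_{j=1}^k\int\log\cosh^2r(x)\;|e^{-i\tau P}e_j(x)|^2\,dx\Big]-\varepsilon k .
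\]
Finally, we average over $Z'$. The unit vectors $e^{-i\tau P}e_j$ do not depend on $Z'$, and by stationarity, the mean of $\log\cosh^2r(x)$ is $\varphi(Z(x))$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{switch}]
We check (\ref{hyp}) with $s=0$ and any $\gamma<\gamma_2$. Fix $\varepsilon>0$ and let $\eta$ be given by Lemma \ref{onestep}. Let $L\subset\cH_0$ be null and $\eta'$-high, of dimension $k$. Set
\[
 \tilde U_n=\Phi_{Z_{n+1}}U_n\Phi_{Z_n}^{-1},\qquad L_n=\Phi_{Z_n}U_{n-1}\cdots U_1L .
\]
Since the maps $\Phi_Z^{\pm1}$ are uniformly bounded,
\[
 \cJ(U_m\cdots U_1,L)\ge\sum_{n=1}^m\cJ(\tilde U_n,L_n)-Ck .
\]
Condition on the first $n-1$ blocks and on $(c_n,Z_n)$. This determines the null subspace $L_n$ and, by Assumption C, does not change the law of $(\tau_n,Z_{n+1})$. The operator $\tilde U_n$ is then the operator $BV(\tau)$ of Lemma \ref{onestep}.

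By (\ref{apriori}) with $s=0$ and $s=-1$, the space $L_n$ is $C_{m,T}\,\eta'$-high on the event $\{S_{n-1}\le T\}$. If $C_{m,T}\,\eta'\le\eta$, then Lemma \ref{onestep} applies on this event. On its complement, the conditional expectation of $\cJ(\tilde U_n,L_n)$ is at least $-Ck$. Since $\varphi(Z_n(x))$ is bounded, we get
\[
 \E\big[\cJ(U_m\cdots U_1,L)\big]\ge mk\,\big(\gamma_2-\varepsilon-C\,\Prob\{S_m>T\}-C/m\big),
\]
where $C$ does not depend on $m$ or $T$. Choose $m$ large, then $T$ large, and then $\eta'$ small. The first assertion now follows from Theorem \ref{criterion}.

If $Z(0)$ is deterministic, then $Z$ is a deterministic constant, by stationarity and continuity. Otherwise, $\varphi$ is continuous and strictly positive. Since $Z$ takes its values in a fixed compact subset of $(0,\infty)$, we then have $\gamma_2>0$.
\end{proof}

Combining the two sources of growth gives a complete answer for isotropic media with Poisson switching.

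\begin{cor}\label{dichotomy}
Suppose that Assumptions A and C hold, that $\tau$ is exponential, and that the block is isotropic. Then exactly one of the following holds.
\begin{itemize}
\item[(a)] The impedance is a deterministic constant, and $c$ is almost surely constant in $x$. In this case, (\ref{wave}) is a time change of the free wave equation, and the energy of every solution is bounded.
\item[(b)] The medium amplifies at a positive rate.
\end{itemize}
\end{cor}

\begin{proof}
If $Z$ is not a deterministic constant, then (b) holds by Theorem \ref{switch}. Otherwise, we may assume that $Z=1$, and Assumption B holds. If $c$ is almost surely constant in $x$, then (\ref{system}) conserves $\int(|v|^2+|\nabla u|^2)\,dx$, and we are in case (a). If not, stationarity and isotropy imply that $\partial_1c(0)\ne0$ with positive probability. On this event, the ray starting from $(0,e_1)$ has $|\xi(t)|\ne1$ for all small $t>0$. Since $\tau$ is independent of $c$ and takes arbitrarily small values, $\Prob\{\mu(0,e_1)\ne1\}>0$. Then (b) holds by Theorem \ref{smooth}.
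\end{proof}

\begin{rem}
Some restriction on the data is needed for a rate that does not depend on them. If the coefficients do not depend on $x$, then $|\hat v|^2+|\xi|^2|\hat u|^2$ grows at rate at most $C|\xi|$. Data whose Fourier transform is supported near the origin then grow arbitrarily slowly. We also note that our results are lower bounds. We do not prove that $t^{-1}\log\cE(t)$ converges, nor do we decide whether the log-normal fluctuations of \cite{CCPS} survive spatial disorder.
\end{rem}

\end{document}
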